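\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\GS}{\mathsf{GS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Sharp Cost of Avoiding Corners in Hypercube Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine how much energy a mixed $p$-spin glass on $[-1,1]^N$ loses by staying away from the corners. Restricting the mean square of the coordinates to at most $1-\eps$ lowers the limiting ground state energy by $(C_*+o(1))\sqrt{\xi''(1)}\,\eps^{3/2}$, where $C_*>0.76$ does not depend on the mixture $\xi$. Sellke had proved a lower bound with constant $2/3$. The main step is a proof, for general mixtures, of Pankov's scaling law for the zero-temperature Parisi order parameter.
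\end{abstract}

\section{Introduction}

Fix a nonzero mixture $\xi(t)=\sum_{p\ge2}c_p^2t^p$ with $\sum_p2^pc_p^2<\infty$. The mixed $p$-spin Hamiltonian is
\[
H_N(x)=\sum_{p\ge2}\frac{c_p}{N^{(p+1)/2}}\sum_{i_1,\dots,i_p=1}^N\mathsf g_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p},
\]
where the coefficients $\mathsf g_{i_1,\dots,i_p}$ are independent standard Gaussians. We maximize it over the solid cube $[-1,1]^N$. With $|x|_2^2=\frac1N\sum_ix_i^2$, the corners are the points of the cube with $|x|_2=1$. The cost of avoiding them is
\[
\Delta(\eps)=\lim_{N\to\infty}\E\Big[\max_{x\in[-1,1]^N}H_N(x)-\max_{x\in[-1,1]^N,\ |x|_2^2\le1-\eps}H_N(x)\Big].
\]
The limit exists, as we explain in Section~\ref{sec:explicit}. By Gaussian concentration it is an exact threshold. For each $\eta>0$, with probability $1-e^{-\Omega(N)}$, every $x$ within $\Delta(\eps)-\eta$ of the maximum energy has $|x|_2^2>1-\eps$, while some $x$ within $\Delta(\eps)+\eta$ of it does not.

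Gamarnik and Jagannath \cite{GJ} conjectured that $\Delta(\eps)>0$, in the course of proving limitations on message passing algorithms. Sellke \cite{Sel} confirmed this by adapting Subag's Hessian ascent \cite{Sub}. His main theorem says that
\begin{equation}\label{eq:sellke}
\Delta(\eps)\ge\int_{1-\eps}^1\sqrt{(1-t)\xi''(t)}\,dt=\Big(\frac23+o(1)\Big)\sqrt{\xi''(1)}\,\eps^{3/2}.
\end{equation}
He did not expect this to be tight. He also suggested two other routes to positivity, through the generalized TAP free energy \cite{CPS} and through constrained Parisi formulas \cite{JS}. We follow the second. We are not aware of an earlier improvement of \eqref{eq:sellke}, or of a matching upper bound.

The behavior of $\Delta$ near $0$ is governed by the zero-temperature Parisi order parameter $\gamma_{\rm P}(t)$ near $t=1$. For the Sherrington--Kirkpatrick (SK) model, physicists predict a linear pseudogap in the local fields, an idea going back to \cite{TAP}, and Pankov \cite{Pan} proposed an exact self-similar solution with $\gamma_{\rm P}(t)\sim\mathrm{const}\cdot(1-t)^{-1/2}$. For general mixtures, Auffinger, Chen and Zeng \cite{ACZ} proved that $d\gamma_{\rm P}$ has infinite support. For the SK model, Lopatto \cite{Lop} proved full replica symmetry breaking at positive temperature, and full support at zero temperature is proved in \cite{HBC,OAI}. Estimates near the endpoint for that model appear in \cite[Theorem 1.2]{HBC} and \cite[Proposition 7.2]{HCKO}. To our knowledge Pankov's law was open even for SK.

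Our main result identifies $\Delta(\eps)$ to leading order.

\begin{theorem}\label{thm:main}
There is a universal constant $C_*$ such that for every mixture $\xi$,
\[
\lim_{\eps\downarrow0}\frac{\Delta(\eps)}{\sqrt{\xi''(1)}\,\eps^{3/2}}=C_*.
\]
It is given by \eqref{eq:Cstar} below and satisfies $0.76<C_*\le\frac43a_*$, with $a_*$ as in Theorem~\ref{thm:pankov}.
\end{theorem}

We also improve \eqref{eq:sellke} at every fixed $\eps$.

\begin{theorem}\label{thm:explicit}
For every mixture $\xi$ and every $\eps\in(0,1]$,
\[
\Delta(\eps)\ge\int_{1-\eps}^1\sqrt{\eps\sin\Big(\frac{\pi(1-t)}{2\eps}\Big)\xi''(t)}\;dt.
\]
\end{theorem}

The integrand is strictly larger than the one in \eqref{eq:sellke} on $(1-\eps,1)$. As $\eps\to0$ it gives the constant $\int_0^1\sqrt{\sin(\pi r/2)}\,dr=0.7627\ldots$. The main input to Theorem~\ref{thm:main} is the following.

\begin{theorem}\label{thm:pankov}
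There is exactly one $a=a_*>0$ for which the system
\begin{equation}\label{eq:profile}
\hat\sigma''=-2a-\frac1{\hat\sigma},\qquad \hat v''=-\frac{2\hat v}{\hat\sigma^2}
\end{equation}
has positive even solutions on $(-1,1)$ with $\hat\sigma(\pm1)=0$ and $\hat v(u)=O((1-|u|)^{3/4})$. We have $a_*\le\sqrt2$, and for every mixture $\xi$,
\[
\lim_{t\uparrow1}\gamma_{\rm P}(t)\sqrt{\xi''(1)(1-t)}=a_*.
\]
\end{theorem}

Pankov's numerical solution corresponds to $a_*\approx0.64$, which would place $C_*$ between $0.76$ and $0.86$. We do not use this value, and we have no closed form for $C_*$.

To prove Theorem~\ref{thm:pankov} we zoom in on the Parisi equations near $t=1$. Shape inequalities give compactness and exclude gaps in the limit. These inequalities and the gap argument adapt those of \cite{Lop,HBC}. The new difficulty is that a limit could oscillate in $\log(1-t)$. We rule this out with a monotonicity formula for a relative entropy, which compares the solution with its own derivative under scaling. The strategy resembles Weiss's for the obstacle problem \cite{Wei}, and one term of the formula is a pairing of Lasry--Lions type \cite{LL}. Theorem~\ref{thm:main} follows by showing that the constraint $|x|_2^2\le1-\eps$ perturbs the Parisi problem only at scale $1-t\asymp\eps$.

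Our assumptions on $\xi$ are slightly stronger than those of \cite{Sel}, which allows a linear term and any exponential decay. They are the assumptions under which Proposition~\ref{prop:parisi} is stated in the literature, and that is the only reason for them. A linear term would merely extend the time variable below by an interval on which $\gamma=0$.

\section{Proof of Theorem~\ref{thm:explicit}}\label{sec:explicit}

Multiplying $H_N$ by a constant, we assume $\xi''(1)=1$ from now on. We measure time backwards from $t=1$, setting
\[
s=\xi'(1)-\xi'(t)\in[0,S],\qquad S=\xi'(1),\qquad g(s)=1-t.
\]
Then $g$ is increasing, convex and smooth on $[0,S)$, with $g(0)=0$ and $g'(0)=1$. Given $s_0\in[0,S]$, $\lambda\ge0$, and a nonincreasing integrable $\gamma\ge0$ on $(s_0,S)$, let $\Phi$ solve
\begin{equation}\label{eq:pde}
\Phi_s=\tfrac12\Phi_{xx}+\tfrac12\gamma(s)(\Phi_x^2-1),\qquad \Phi(s_0,x)=\max_{|m|\le1}\big(mx+\lambda(1-m^2)\big),
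\end{equation}
and put
\[
\cP_{s_0}(\gamma,\lambda)=\Phi(S,0)+\tfrac12\int_{s_0}^Sg\gamma\,ds-\lambda g(s_0).
\]

\begin{proposition}[{\cite[Theorem 5]{CP}, \cite{AC}}]\label{prop:parisi}
Let $q\in[0,1]$ and $g(s_0)=1-q$. Then
\[
\lim_{\delta\downarrow0}\lim_{N\to\infty}\E\max_{x\in[-1,1]^N,\ ||x|_2^2-q|<\delta}H_N(x)=\GS(q):=\inf_{\gamma,\lambda}\cP_{s_0}(\gamma,\lambda).
\]
For $q=1$ the infimum is attained with $\lambda=0$, at a function $\gamma_{\rm P}$.
\end{proposition}

Compared with \cite{CP}, we have changed the time variable, reversed the sign of $\lambda$, and added a function of time to $\Phi$. Negative values of $\lambda$ can be omitted, since they leave $\Phi$ as it is at $\lambda=0$ and increase $\cP$.

We use the standard regularity theory of \eqref{eq:pde}; see \cite{CHL,EMS,HBC}. For $s>s_0$, $\Phi$ is even, smooth and strictly convex in $x$, with $|\Phi_x|<1$. If $\gamma\le C$ on $[s-\delta,s]$, each $x$-derivative at time $s$ is bounded in terms of $C$ and $\delta$. The solution is monotone in the initial datum. Together with its $x$-derivatives, it depends continuously on that datum and on $\gamma\in L^1$. Comparison with $\pm x$ and with the heat equation gives $0\le\Phi-|x|\le Ce^{-x^2/4s}$, with $C$ locally bounded in $s>0$ and $\lambda$.

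\begin{lemma}\label{lem:cut}
Let $s_0<s_1$ and $\lambda'=(\lambda-\frac12\int_{s_0}^{s_1}\gamma)_+$. Then
\[
\cP_{s_0}(\gamma,\lambda)\ge\cP_{s_1}(\gamma,\lambda')+\lambda'\big(g(s_1)-g(s_0)\big)+\tfrac12\int_{s_0}^{s_1}\big(g-g(s_0)\big)\gamma\,ds .
\]
Consequently $\GS$ is nondecreasing and $\Delta(\eps)=\GS(1)-\GS(1-\eps)$.
\end{lemma}

\begin{proof}
For $|m|\le1$, the function $mx+(\lambda-\frac12\int_{s_0}^s\gamma)(1-m^2)$ solves the equation in \eqref{eq:pde} and starts below $\Phi$. Hence $\Phi(s_1,x)\ge\max_{|m|\le1}(mx+\lambda'(1-m^2))$. The inequality follows from monotonicity in the datum and $\frac12\int_{s_0}^{s_1}\gamma-\lambda\ge-\lambda'$.

Covering $[0,q]$ by finitely many short intervals and using concentration bounds the expected maximum over $|x|_2^2\le q$ above by $\GS(q)+o(1)$. For the matching lower bound, shrink a point with $|x|_2^2<q+\delta$ slightly and use the Lipschitz bound on $H_N$ from \cite[Lemma 2.3]{Sel}.
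\end{proof}

Write $u=\Phi_x$, $\sigma=\Phi_{xx}$ and $\Lambda=\Phi-xu$. We will often use $u\in(-1,1)$ as the space variable, so that $\partial_x=\sigma\partial_u$, and we write $\partial_s^u$ for the time derivative at fixed $u$. Then $\Lambda(s,\pm1)=0$, $\Lambda(s_0,u)=\lambda(1-u^2)$, and
\begin{equation}\label{eq:legendre}
\Lambda_u=-x,\quad\Lambda_{uu}=-\frac1\sigma,\quad\partial_s^u\Lambda=\frac\sigma2-\frac\gamma2(1-u^2),\quad\partial^u_s\sigma=\frac{\sigma^2}2(\sigma_{uu}+2\gamma).
\end{equation}
Let $M$ be a martingale that runs as $s$ decreases from $s_1$ to $s_0$, has volatility $\tilde\sigma\ge0$, and lies in $(-1,1)$ for $s>s_0$. It\^o's formula and \eqref{eq:legendre} give, with $\sigma=\sigma(s,M_s)$,
\begin{equation}\label{eq:ito}
\E\Lambda(s_1,M_{s_1})=\lambda\E(1-M_{s_0}^2)+\int_{s_0}^{s_1}\E\Big[\tilde\sigma+\frac{(\sigma-\tilde\sigma)^2}{2\sigma}-\frac\gamma2(1-M_s^2)\Big]ds.
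\end{equation}
Localization is removed by bounded and monotone convergence. This is the verification identity behind the martingale problem of \cite{EMS}.

Until the end of Section~\ref{sec:pankov} we take $s_0=\lambda=0$. Let $X$ be the diffusion with drift $\gamma u$ and unit volatility that starts at $X_S=0$ and runs as $s$ decreases. Its density $\rho$ solves $-\rho_s=\frac12\rho_{xx}-(\gamma u\rho)_x$. Put
\[
\av\varphi=\int_\R\varphi\rho\,dx,\qquad\D=\partial_s-\tfrac12\partial_x^2-\gamma u\partial_x,\qquad\text{so that}\quad\frac d{ds}\av\varphi=\av{\D\varphi}.
\]
We will need the functions
\[
z=-\frac{\sigma_x}\sigma,\quad k=z-\gamma u,\quad\kappa=z_x-2\gamma\sigma,\quad V=\gamma u-\frac{\rho_x}\rho,\quad w=\rho\sigma,\quad\ell=-\frac{w_x}w=V+k.
\]
From $\D(\varphi_x)=(\D\varphi)_x+\gamma\sigma\varphi_x$ and $\D(\varphi\psi)=\varphi\D\psi+\psi\D\varphi-\varphi_x\psi_x$ we obtain
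\begin{equation}\label{eq:D}
\D u=0,\qquad\D\sigma=\gamma\sigma^2,\qquad\D z=-z\kappa,\qquad\partial_s^u\sigma=-\tfrac12\sigma\kappa.
\end{equation}
The next lemma is essentially contained in \cite{Lop,HBC}. We include a proof in our notation. At a jump of $\gamma$ it holds with either one-sided value.

\begin{lemma}\label{lem:shape}
For $0<s<S$ and $x\ge0$:
\begin{enumerate}
\item[(a)] $\kappa\ge0$ and $-z\kappa\le\kappa_x\le\frac12z\kappa$;
\item[(b)] $k\ge z/2\ge\gamma u$ and $k\ge x/s$;
\item[(c)] $0\le V\le\gamma+x/(S-s)$, $V_x\ge0$ and $V_{xx}\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By approximation we may replace the datum $|x|$ by $\beta^{-1}\log(2\cosh\beta x)$, and assume that $\gamma\le\beta$ is smooth and vanishes near $S$. We call this the \emph{regularized problem}. In it, $\sigma\cosh^2(\beta x)$ solves a linear equation with bounded smooth coefficients and constant initial value. Hence $z$ and its derivatives are bounded. The same is true of $V-x/(S-s)$, by the Brownian bridge representation of $\rho e^{-\gamma\Phi}$. This justifies the maximum principle below. Recall that $\gamma'\le0$.

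By \eqref{eq:D}, $(\D+z\partial_x)\kappa=-(\kappa+\gamma\sigma)\kappa-2\gamma'\sigma$. Initially $\kappa=2(\beta-\gamma(0))\sigma\ge0$. So $\kappa\ge0$, and integrating in $x$ gives $z\ge2\gamma u$. The odd functions $Q_j=\kappa_x+jz\kappa$ satisfy
\[
\big(\D+z\partial_x+(1+j)z_x+2\kappa\big)Q_j=z\kappa\big[j(2+j)z_x+(1-j)\gamma\sigma\big]+2(1-j)\gamma'\sigma z.
\]
For $x\ge0$, the right side is $3z\kappa z_x\ge0$ when $j=1$, and $-\frac34z\kappa^2+3\gamma'\sigma z\le0$ when $j=-\frac12$. Initially $\kappa_x=-z\kappa$. This proves (a).

Next, $k_s=\frac12k_{xx}-kk_x+\gamma\sigma z-\gamma'u$, and initially $k\ge\beta\tanh\beta x$. So on $x\ge0$, $k$ dominates the solution $-\partial_x\log\E\,\mathrm{sech}\,\beta(x+\sqrt s\,\mathsf g)$ of Burgers' equation, where $\mathsf g$ is standard Gaussian. This solution tends to $x/s$ as $\beta\to\infty$, which proves (b).

Finally, $-V_s=\frac12V_{xx}-VV_x-\gamma'u$, and $V=x/(S-s)$ near $s=S$. Comparison with $0$ and with $\gamma+x/(S-s)$ gives the first claim of (c). The linear equations for $V_x$ and $V_{xx}$ have sources $-\gamma'\sigma\ge0$ and $\gamma'\sigma z\le0$, which gives the other two.
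\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $\gamma=\gamma_{\rm P}$, let $g(s_1)=\eps$, and put $\lambda=\Phi(s_1,0)=\Lambda(s_1,0)$. Since $\sigma$ decreases in $|x|$, the ratio $x/u$ increases, so $\Lambda$ is a concave function of $u^2$. Hence $\Lambda(s_1,u)\ge\lambda(1-u^2)$, that is, $\Phi(s_1,x)\ge\max_{|m|\le1}(mx+\lambda(1-m^2))$. Using $(\gamma,\lambda)$ in the formula for $\GS(1-\eps)$ therefore gives
\begin{equation}\label{eq:lower}
\Delta(\eps)\ge\eps\,\Phi(s_1,0)+\tfrac12\int_0^{s_1}g\gamma\,ds.
\end{equation}

Let $W$ be a Brownian motion. The martingale $\E[\mathrm{sign}(W_1)\mid W_r]$ has second moment $\frac2\pi\arcsin r$. Its volatility has mean $\sqrt{2/\pi}$ and second moment $\frac2\pi(1-r^2)^{-1/2}$. The time change $r=\cos(\pi g(s)/2\eps)$ produces a martingale $M$ with $M_{s_1}=0$ and
\[
\E(1-M_s^2)=\frac{g}\eps,\qquad\E\tilde\sigma^2=\frac{g'}\eps,\qquad(\E\tilde\sigma)^2=\frac{g'}\eps\sin\frac{\pi g}{2\eps}.
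\]
By \eqref{eq:ito}, the right side of \eqref{eq:lower} is at least $\eps\int_0^{s_1}\E\tilde\sigma\,ds$. Since $g'=1/\xi''(t)$ and $|ds|=\xi''(t)\,dt$, this is the claimed integral.
\end{proof}

\section{Proof of Theorem~\ref{thm:pankov}}\label{sec:pankov}

Define
\[
G=\av{1-u^2},\qquad A=\av\sigma,\qquad F=\frac{\av{\sigma^2z^2}}{2\av{\sigma^3}}.
\]
By \eqref{eq:D},
\begin{equation}\label{eq:G}
G'=\av{\sigma^2},\qquad A'=\gamma G',\qquad G''=2\av{\sigma^3}(\gamma-F).
\end{equation}
The second assertion below is a variant of Lopatto's crossing property \cite{Lop}.

\begin{lemma}\label{lem:F}
For every $\gamma$ we have $\gamma^2G\le2G'$, and $F$ is nonincreasing in $s$.
\end{lemma}

\begin{proof}
Integrating $z\ge2\gamma u$ from infinity gives $\sigma\ge\gamma(1-u^2)$. Hence $A\ge\gamma G$ and $G'\ge\gamma\int w(1-u^2)\,dx$. Also $G'=\int wu_x\,dx=\int w\ell u\,dx\ge\gamma\int wu^2dx$. Adding the last two bounds gives $2G'\ge\gamma A\ge\gamma^2G$.

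For the second assertion we work in the regularized problem, on $x\ge0$. The density of $u(s,X_s)$ is $\rho/\sigma$, and its forward equation reads
\begin{equation}\label{eq:Pi}
-\partial_s^u\log\frac\rho\sigma=\Pi:=\frac{w_{xx}+zw_x}{2w}=\tfrac12\big[V^2-V_x+V(z-2\gamma u)-\kappa-\gamma\sigma-\gamma uk\big].
\end{equation}
Since $(\gamma\sigma+\gamma uk)_x=\gamma u\kappa$, Lemma~\ref{lem:shape} gives $\Pi_x\ge-\frac12(\kappa_x+\gamma u\kappa)$. Put $\phi=z^2-2F\sigma$. This function is increasing and $\av{\sigma^2\phi}=0$, so $Y(x)=\int_x^\infty\rho\sigma^2\phi$ is nonnegative and $Y(0)=0$.

The function $T=\rho\sigma^2z-Y$ vanishes at $0$ and at $\infty$, and
\[
T_x=\rho\sigma^3\big[z_x/\sigma-z\ell/\sigma-2F\big].
\]
The bracket is nonincreasing. Indeed $(z_x/\sigma)_x=(\kappa_x+z\kappa)/\sigma\le\frac32z\kappa/\sigma$, while $(z\ell/\sigma)_x\ge(z_xk+zk_x)/\sigma\ge\frac32z\kappa/\sigma$. Hence $T\ge0$.

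Now differentiate $F$ in the variable $u$, using \eqref{eq:D}, \eqref{eq:Pi} and $z=-\sigma_u$, and integrate by parts:
\begin{align*}
-\av{\sigma^3}F'&=\int_0^\infty\rho\sigma^2\big[\phi(\Pi+\tfrac32\kappa)+\tfrac12z^2\kappa-z\kappa_x\big]dx\\
&\ge\int_0^\infty\big[\tfrac12\rho\sigma^2z^2\kappa-T\kappa_x-\tfrac12Y\gamma u\kappa\big]dx\ \ge\ \tfrac12\int_0^\infty Yk\kappa\,dx\ \ge\ 0 .
\end{align*}
The middle inequality on the last line uses $\kappa_x\le\frac12z\kappa$.
\end{proof}

Now let $\gamma=\gamma_{\rm P}$. The derivative of $\cP_0$ in a direction $\dot\gamma$ is $\frac12\int(g-G)\dot\gamma\,ds$, because $\D\dot\Phi=-\frac12\dot\gamma(1-u^2)$; see \cite{CHL,EMS}. The directions $1_{(0,s)}$ and $\pm\gamma$ give
\begin{equation}\label{eq:opt}
J(s):=\int_0^s(g-G)\ge0,\qquad\int_0^S\gamma J'\,ds=0.
\end{equation}
Let $Z$ be the zero set of $J$ in $(0,S)$, and call the components of its complement \emph{gaps}. By \eqref{eq:opt}, $\gamma$ is constant on each gap, $G=g$ and $G'\le g'$ on $Z$, and $G(0+)=0$.

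Observe that
\begin{equation}\label{eq:bdd}
\text{if $\gamma$ is bounded near $0$, then $G(s)\ge c\sqrt s$ for small $s$.}
\end{equation}
Indeed $\rho$ is then bounded below on $[-1,1]$ as $s\to0$, and $\sigma\le C/\sqrt s$, so $|u|\le\frac12$ for $|x|\le c\sqrt s$. The conclusion of \eqref{eq:bdd} contradicts $J\ge0$, so $Z$ accumulates at $0$. Applying Lemma~\ref{lem:F} at the least point $s_+\ge s$ of $Z$ gives
\begin{equation}\label{eq:apriori}
\gamma(s)^2\le2g'(s_+)/g(s_+)\le(2+o(1))/s\qquad(s\to0).
\end{equation}

For $r>0$ define the rescalings
\[
\gamma^r(s)=\sqrt r\,\gamma(rs),\qquad\Phi^r(s,x)=\frac{\Phi(rs,\sqrt r\,x)}{\sqrt r},\qquad\rho^r(s,x)=\frac{\rho(rs,\sqrt r\,x)}{\sqrt r}.
\]
They solve the same equations, with $G^r(s)=G(rs)/r$.

\begin{lemma}\label{lem:compact}
Let $r_n\to0$ with $G(r_n)/r_n\to1$. Along a subsequence, $\gamma^{r_n}$ converges in $L^1_{\rm loc}[0,\infty)$, and $\Phi^{r_n},\rho^{r_n}$ converge with their $x$-derivatives, locally uniformly on $(0,\infty)\times\R$. The limit, which we call a \emph{blow-up}, solves the same equations and satisfies Lemma~\ref{lem:shape} with $S=\infty$. For $s$ in a compact interval,
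\begin{equation}\label{eq:tails}
\frac{e^{-Cx^2}}C\le\sigma\le Ce^{-x^2/2s},\qquad\frac{e^{-C|x|}}C\le\rho\le Ce^{C|x|},\qquad|z|+\kappa+|\kappa_x|\le C(1+|x|)^C,
\end{equation}
where $C$ depends only on the interval. The upper bounds also hold along the sequence, so $G$ and $A$ converge.
\end{lemma}

\begin{proof}
Convergence of $\gamma^{r_n}$ and $\Phi^{r_n}$ follows from \eqref{eq:apriori} and Helly's theorem. The upper bound on $\sigma$ follows from $z\ge x/s$. The lower bound follows from $\D\sigma\ge0$, $\int\sigma\,dx=2$, and the Gaussian lower bound for a diffusion with bounded drift.

By Lemma~\ref{lem:shape}(c), $-C-o(1)x\le\rho_x/\rho\le C$ for $x\ge0$. With $G(1)\to1$, this bounds $\rho(1,0)$ above and below. For a fixed smooth bump function $\zeta$ it also gives $|\frac d{ds}\av\zeta|\le C\av\zeta$, which carries these bounds to other times. Parabolic regularity then gives convergence of $\rho^{r_n}$.

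Since $z$ is increasing, $z(x)\le\log(\sigma(x)/\sigma(x+1))\le C(1+x^2)$ for $x\ge0$. Since $\kappa_x\ge-z\kappa$, we have $\kappa\ge\kappa(x)/e$ on an interval of length $1/(1+z(x+1))$ to the right of $x$. The integral of $\kappa$ over that interval is at most $z(x+1)$. This bounds $\kappa$, and $|\kappa_x|\le|z|\kappa$.
\end{proof}

\begin{lemma}\label{lem:nogap}
We have $G(s)/s\to1$ as $s\to0$.
\end{lemma}

\begin{proof}
On a gap $(s_-,s_+)$ near $0$, the function $\gamma-F$ is nondecreasing by Lemma~\ref{lem:F}. By \eqref{eq:G}, $G'$ is therefore largest at an endpoint, so $G'\le g'(s_+)$ on the gap. Thus $G'\le1+o(1)$ near $0$, and $G(s)\le(1+o(1))s$.

Suppose $s_-/s_+\to0$ along a sequence of gaps tending to $0$. A blow-up at the scales $s_+$ then has $\gamma$ constant on $(0,1)$ and $G(s)\le s$. This contradicts \eqref{eq:bdd}, whose proof also applies to blow-ups. So $s_+/s_-$ is bounded. For $s$ in a gap we conclude that $G(s)\ge g(s_+)-g'(s_+)(s_+-s)\ge g(s)-Cs^2$.
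\end{proof}

We now fix a blow-up and use the same letters for it. By Lemma~\ref{lem:nogap}, a rescaling of a blow-up is a blow-up, and $G(s)=s$. So \eqref{eq:G} and \eqref{eq:tails} give
\begin{equation}\label{eq:limit}
\av{\sigma^2}=1,\qquad A'=\gamma=F\ge c/\sqrt s.
\end{equation}
Define even functions $v$, $h$ and $\Omega$ by
\[
P(x)=\int_0^x\rho,\qquad v(x)=\int_x^\infty\sigma P\quad(x\ge0),\qquad h=\frac{sw}{2v},\qquad\Omega=\log h.
\]
The equations for $u$ and $\rho$ give $\sigma P_s-\rho u_s=-\frac12w_x$, and hence
\begin{equation}\label{eq:v}
\partial_s^uv=\tfrac12w=-\tfrac12(v_{xx}+zv_x)=-\tfrac12\sigma^2v_{uu}.
\end{equation}
Thus $h\equiv1$ exactly when $v$ is linear in $s$ at fixed $u$. Integration by parts gives
\begin{equation}\label{eq:masses}
\int\sigma v\,dx=\frac s2=\int\sigma hv\,dx,\qquad B:=\int v\,dx=\av\Lambda .
\end{equation}
For $x\ge0$ we have $-v_x/v\le\sigma/(1-u)\le e(1+z(x+1))$, so $\Omega$ and $\Omega_x$ grow at most polynomially. Together with \eqref{eq:tails}, this justifies the differentiations and integrations by parts below.

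We measure the failure of self-similarity by an entropy and its Fisher information:
\[
f(h)=h\log h-h+1,\qquad\cE=\int f(h)\,v\,dx,\qquad I=\frac s2\int\frac{h_x^2}h\,v\,dx.
\]

\begin{lemma}\label{lem:lsi}
At every time, $\cE\le2I$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that for $\mu=v$ and for $\mu=hv$,
\begin{equation}\label{eq:drift}
\mu e^{x^2/2s}\quad\text{and}\quad\mu/\sqrt\sigma\quad\text{are nonincreasing on }(0,\infty).
\end{equation}
For $hv=sw/2$ this holds because $\ell\ge k\ge\max(x/s,z/2)$. For $v$ we use the monotone form of l'H\^opital's rule, at $\infty$ and at $0$. Up to a positive constant, the ratio of the derivatives of $v$ and $e^{-x^2/2s}$ is
\[
\Big[\sigma e^{\gamma\Phi+x^2/2s}\Big]\cdot\frac{\int_0^x\rho}{\int_0^xe^{\gamma\Phi}}\cdot\int_0^1e^{\gamma(\Phi(rx)-\Phi(x))}dr .
\]
The three factors are nonincreasing, because $k\ge x/s$, $V\ge0$, and $\Phi$ is even and convex. Similarly, the ratio of the derivatives of $v$ and $\sqrt\sigma$ is
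\[
\frac{2P}{z/\sqrt\sigma}=\frac{2\int_0^x\rho}{\int_0^x(z_x+z^2/2)\sigma^{-1/2}}.
\]
This is nonincreasing, because $(\log\rho\sqrt\sigma)_x=\gamma u-V-z/2\le0$ and $(z_x+z^2/2)_x=\kappa_x+z\kappa\ge0$.

\emph{Step 2.} If $\mu$ satisfies \eqref{eq:drift} and $\varphi(0)=0$, then expanding $\int(\varphi_x-\varphi/x)^2\mu\ge0$ gives the Hardy inequality $\int\varphi^2\mu\le s\int\varphi_x^2\mu$. Let $h_0=h(0)$. We have the elementary bounds
\[
h_0f(h/h_0)\le\begin{cases}\frac12h\log^2(h/h_0),&h\ge h_0,\\[2pt]2(\sqrt{h_0}-\sqrt h)^2,&h\le h_0.\end{cases}
\]
Apply the Hardy inequality to $(\log(h/h_0))_+$ with $\mu=hv$, and to $(\sqrt{h_0}-\sqrt h)_+$ with $\mu=v$. Adding gives $\int h_0f(h/h_0)v\le I$. The left side decreases if $h_0$ is replaced by the mean $\bar h=B^{-1}\int hv$, and it then equals $\cE-Bf(\bar h)$. So
\begin{equation}\label{eq:var}
\cE-Bf(\bar h)\le I.
\end{equation}

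\emph{Step 3.} It remains to show that $\cE\ge2Bf(\bar h)$. Put $\tau=\sigma/\sigma(s,0)\in(0,1]$. By Lemma~\ref{lem:shape}(a), $-\sigma_{uu}=\kappa/\sigma+2\gamma$ is nondecreasing in $|u|$. So $\tau$ is concave in $u^2$, and $\tau\ge1-u^2$. The mean of $\tau$ under the weight $\sqrt\sigma\,dx$ is therefore
\[
\frac{\int_0^1\tau^{1/2}du}{\int_0^1\tau^{-1/2}du}\ge\frac{\pi/4}{\pi/2}=\frac12 .
\]
Since $\tau$ decreases in $|x|$, \eqref{eq:drift} shows that its means under $v\,dx$ and $hv\,dx$ are also at least $\frac12$. By \eqref{eq:masses} these means are $\theta$ and $\theta/\bar h$ for some $\theta<1$. Hence $2\theta-1\ge\max(0,d)$, where $d=\bar h-1$. Jensen's inequality for the weight $(1-\tau)v$ now gives
\[
\frac\cE B\ge(1-\theta)f\Big(1+\frac d{1-\theta}\Big)=\int_0^d\frac{d-r}{1-\theta+r}\,dr\ge2\int_0^d\frac{d-r}{1+r}\,dr=2f(\bar h).
\]
The last inequality holds because $r\le2\theta-1$ for $r$ between $0$ and $d$. Combining this with \eqref{eq:var} finishes the proof.
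\end{proof}

\begin{lemma}[Monotonicity formula]\label{lem:mono}
Let $D(s)=\frac12\int_0^s\av{\sigma(r\kappa-1)^2}\,dr$, where the integrand is evaluated at time $r$. Then for almost every $s$,
\begin{equation}\label{eq:mono}
s\cE'=\cE+I+D+s\gamma\int\sigma f(h)v\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Put $y=\av{\sigma z_x}=\av{\sigma\kappa}+2\gamma$. From \eqref{eq:D},
\[
\D\Lambda=\sigma-\tfrac\gamma2(1-u^2),\qquad\D(\sigma z_x)=-\sigma\kappa^2+2\gamma\D(\sigma^2).
\]
With \eqref{eq:limit}, this gives $B'=A-\frac12s\gamma$ and $y'=-\av{\sigma\kappa^2}$. Hence the derivative of $\frac32sA-\frac12s^2y-B$ is $\frac12A-s\av{\sigma\kappa}+\frac12s^2\av{\sigma\kappa^2}=D'$. By \eqref{eq:tails} and rescaling, each of the three terms is $O(s^{3/2})$. Therefore
\begin{equation}\label{eq:Dformula}
D=\tfrac32sA-\tfrac12s^2y-B.
\end{equation}

Next, $\D=\partial_s^u-\frac12(\partial_x^2+z\partial_x)$. Also $\partial_s^u\log w=-\Pi-\kappa$, by \eqref{eq:D} and \eqref{eq:Pi}. Combining these with \eqref{eq:v} gives
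\[
\D\Omega=\frac1s-\kappa+\frac12\Omega_x^2-z\Omega_x-\frac{(w\Omega_x)_x}w .
\]
In $\D(\sigma\Omega)$ the term containing $z\Omega_x$ cancels, and the last term has $\av\cdot$-integral zero. So
\begin{equation}\label{eq:Hprime}
\frac d{ds}\av{\sigma\Omega}=\gamma\av{\sigma^2\Omega}+\frac12\av{\sigma\Omega_x^2}+\frac As-y+2\gamma .
\end{equation}
Finally,
\[
\cE=\frac s2\big(\av{\sigma\Omega}-A\big)+B,\qquad I=\frac{s^2}4\av{\sigma\Omega_x^2},\qquad\int\sigma f(h)v\,dx=\frac s2\av{\sigma^2\Omega},
\]
the last by \eqref{eq:masses}. Differentiating the first identity and inserting \eqref{eq:Dformula} and \eqref{eq:Hprime} gives \eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pankov}]
By Lemmas~\ref{lem:lsi} and~\ref{lem:mono} and by \eqref{eq:limit},
\begin{equation}\label{eq:rigid}
s\frac d{ds}\big(s^{-3/2}\cE\big)\ge s^{-3/2}D+\frac cs\int\sigma f(h)v\,dx\ge0 .
\end{equation}
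The quantities $s^{-3/2}\cE$ and $s^{-1}\int\sigma f(h)v\,dx$ are the values at time $1$ of the corresponding integrals for a rescaled blow-up. The first is bounded, so the second tends to $0$ along some sequence $s\to\infty$. At time $1$, uniformly over blow-ups, $\sigma$ is locally bounded below and $f(h)v$ has Gaussian tails. Hence $s^{-3/2}\cE\to0$ along the same sequence. This function is nonnegative and nondecreasing, so it vanishes identically. Thus $h\equiv1$, and \eqref{eq:rigid} gives $D\equiv0$, that is, $\kappa\equiv1/s$.

By \eqref{eq:D} and \eqref{eq:v}, it follows that $\sigma=\hat\sigma(u)/\sqrt s$ and $v=s\hat v(u)$. Since $-\sigma_{uu}=\kappa/\sigma+2\gamma$, we get $\gamma=a/\sqrt s$ for a constant $a$, and $0<a\le\sqrt2$ by \eqref{eq:limit} and \eqref{eq:apriori}. The functions $\hat\sigma,\hat v$ solve \eqref{eq:profile}. By \eqref{eq:tails}, $P\le C(1-u)^{-1/4}$ at time $1$, so $\hat v=\int_u^1P\,du=O((1-u)^{3/4})$ for $u\ge0$.

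For uniqueness, consider two solutions with $a_1\le a_2$. At a positive maximum of $\hat\sigma_1-\hat\sigma_2$ the second derivative would be $2(a_2-a_1)+1/\hat\sigma_2-1/\hat\sigma_1>0$. So $\hat\sigma_1\le\hat\sigma_2$. The Wronskian $\hat v_1\hat v_2'-\hat v_2\hat v_1'$ has derivative $2\hat v_1\hat v_2(\hat\sigma_1^{-2}-\hat\sigma_2^{-2})\ge0$. It vanishes at $0$, and also at $1$, because concavity gives $|\hat v_i'|\le\hat v_i/(1-u)$. Hence $\hat\sigma_1=\hat\sigma_2$, $a_1=a_2$, and $\hat v_1,\hat v_2$ are proportional. For a blow-up the normalization $\int\hat v\,du=\frac12$ is fixed by \eqref{eq:masses}.

So there is only one blow-up, it does not depend on $\xi$, and the rescalings converge to it as $r\to0$. By monotonicity of $\gamma_{\rm P}$, this gives $\sqrt s\,\gamma_{\rm P}(s)\to a_*$. Finally, $s\sim\xi''(1)(1-t)$, and $\sqrt s\,\gamma_{\rm P}$ is unchanged when $H_N$ is multiplied by a constant.
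\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We mark the unique blow-up with a star. As functions of $(s,u)$,
\[
\gamma_*=\frac{a_*}{\sqrt s},\qquad\sigma_*=\frac{\hat\sigma}{\sqrt s},\qquad\rho_*=\frac{2\sqrt s\,\hat v}{\hat\sigma},\qquad A_*=2a_*\sqrt s .
\]
A \emph{competitor} is a pair $(\gamma,\lambda)$, where $\lambda\ge0$ and $\gamma\ge0$ is bounded and nonincreasing on $(1,\infty)$. It is \emph{local} if $\gamma=\gamma_*$ for large $s$. For a competitor, solve \eqref{eq:pde} with $s_0=1$, regard $\sigma$ as a function of $(s,u)$, and put
\[
\omega=\frac\sigma{\sigma_*},\qquad f_0(\omega)=\frac{(\omega-1)^2}\omega,\qquad e(s)=\int_{-1}^1\rho_*f_0(\omega)\,du,\qquad\cJ(\gamma,\lambda)=\frac12\int_1^\infty e\,ds.
\]
The constant in Theorem~\ref{thm:main} is
\begin{equation}\label{eq:Cstar}
C_*=\frac43a_*-\inf_{\gamma,\lambda}\cJ(\gamma,\lambda),
\end{equation}
with the infimum over all competitors.

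\begin{lemma}\label{lem:upper}
The infimum in \eqref{eq:Cstar} is finite, and $\limsup_{\eps\to0}\eps^{-3/2}\Delta(\eps)\le C_*$.
\end{lemma}

\begin{proof}
Let $A,G,J,Z$ refer to $\gamma_{\rm P}$. Apply \eqref{eq:ito} to the martingale $M_s=u_{\rm P}(s,X_s)$, whose volatility is $\sigma_{\rm P}$. For the pair $(\gamma_{\rm P},0)$, \eqref{eq:opt} gives $\GS(1)=\int_0^SA$. If $r\in Z$, then $G(r)=g(r)$, and $\int_r^S\gamma J'\ge0$ for every nonincreasing $\gamma\ge0$. So for every admissible pair,
\begin{equation}\label{eq:excess}
\cP_r(\gamma,\lambda)\ge\GS(1)-\int_0^rA\,ds+\frac12\int_r^S\E\frac{(\sigma-\sigma_{\rm P})^2}\sigma(s,M_s)\,ds.
\end{equation}
By the convergence to the blow-up, $\int_0^rA\sim\frac43a_*r^{3/2}$.

Let $\eps_n\to0$ and $g(s_n)=\eps_n$, so that $s_n\sim\eps_n$. Fix $\eta>0$. By Theorem~\ref{thm:pankov}, the ratio of the endpoints of a gap tends to $1$ near $s=0$. So there are $r_n\in Z$ with $r_n/s_n\to1+\eta$. Take a pair that minimizes $\cP_{s_n}$ up to $o(s_n^{3/2})$, and cut it at $r_n$ by Lemma~\ref{lem:cut}. The resulting pair $(\gamma_n,\lambda_n)$ satisfies
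\[
\cP_{r_n}(\gamma_n,\lambda_n)+c_\eta r_n\lambda_n+c_\eta r_n^2\sup\gamma_n\le\GS(1-\eps_n)+o(r_n^{3/2})\le\GS(1)+o(r_n^{3/2}).
\]
Comparing with \eqref{eq:excess} shows that $\lambda_n/\sqrt{r_n}$ and $\sqrt{r_n}\sup\gamma_n$ are bounded. After rescaling by $r_n$, a subsequence therefore converges to a competitor $(\gamma,\lambda)$. The corresponding functions $\sigma$ converge locally uniformly on $(1,\infty)\times(-1,1)$. Fatou's lemma in \eqref{eq:excess} gives, along this subsequence,
\[
0\le\limsup r_n^{-3/2}\Delta(\eps_n)\le\tfrac43a_*-\cJ(\gamma,\lambda)\le C_*.
\]
Since the sequence $\eps_n$ was arbitrary, letting $\eta\to0$ completes the proof.
\end{proof}

For the reverse inequality we must attach a competitor to $\gamma_{\rm P}$. We first show that local competitors suffice.

\begin{lemma}\label{lem:relax}
For any competitor:
\begin{enumerate}
\item[(a)] $\omega\ge\underline\omega>0$, with $\underline\omega$ depending only on $\lambda$, and $\omega$ is bounded uniformly in $u$, locally in $s>1$.
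\item[(b)] If $\gamma=\gamma_*$ on $[R,\infty)$, then $(1+\underline\omega^{-2}R/s)^{-1/2}\le\omega\le(1-R/s)^{-1/2}$ for $s>R$.
\item[(c)] For almost every $s>1$,
\[
e'\le-\frac1{2s}\int\rho_*\,\omega(\omega+2)f_0(\omega)\,du+(\gamma-\gamma_*)\int\rho_*\sigma_*(\omega^2-1)\,du .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:legendre} and \eqref{eq:profile},
\begin{equation}\label{eq:omega}
\partial_s^u\omega=\tfrac12\omega^2(\sigma_*^2\omega_u)_u+\frac{\omega(1-\omega^2)}{2s}+\sigma_*\omega^2(\gamma-\gamma_*\omega).
\end{equation}
We may compare $\sigma$ with any subsolution or supersolution $\tilde\sigma=\tilde\omega(s)\sigma_*$. Indeed, both functions are continuous on $[-1,1]$ and vanish at $\pm1$. Since $\tilde\sigma$ is concave, at an interior maximum of a violation the last equation in \eqref{eq:legendre} bounds its time derivative by $\gamma(\sigma+\tilde\sigma)|\sigma-\tilde\sigma|$. Gronwall's lemma applies.

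A small constant $\tilde\omega$ is a subsolution of \eqref{eq:omega}. If $\lambda>0$, then $\sigma\to1/(2\lambda)$ locally uniformly in $u$ as $s\downarrow1$, which gives the lower bound in (a). The case $\lambda=0$ follows by continuity. For large $K$, the function $K\sqrt{s/(s-s_1)}$ is a supersolution on $(s_1,s_1+1]$ that is infinite at $s_1$. This gives the upper bound in (a). Where $\gamma=\gamma_*$, the function $(1+b/s)^{-1/2}$ is a subsolution for $b>0$ and a supersolution for $b<0$. This gives (b).

For (c), let $f_1=(\omega-1)^2(\omega+2)/3$. It is convex, and $f_1'=\omega^2f_0'=\omega^2-1$. By \eqref{eq:profile}, $(\sigma_*^2\partial_u\rho_*)_u=(2\gamma_*\sigma_*-1/s)\rho_*$. Multiply \eqref{eq:omega} by $\rho_*f_0'(\omega)$, use convexity, and move both $u$-derivatives onto $\rho_*$. Cutoffs near $u=\pm1$ contribute nothing in the limit, by (a) and \eqref{eq:tails}. We obtain
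\[
e'\le\int\rho_*\Big[\frac{f_0}{2s}+\Big(\gamma_*\sigma_*-\frac1{2s}\Big)f_1-\frac{(\omega+1)^2f_0}{2s}+\sigma_*(\omega^2-1)(\gamma-\gamma_*\omega)\Big]du .
\]
Now (c) follows from $0\le f_1\le(\omega^2-1)(\omega-1)$.
\end{proof}

\begin{lemma}\label{lem:dense}
The infimum in \eqref{eq:Cstar} is unchanged if it is restricted to local competitors.
\end{lemma}

\begin{proof}
Fix a competitor with $\cJ<\infty$. Constants below may depend on it. For large $L$ put $\bar e=L^{-1}\int_L^{4L}e$, so that $L\bar e\to0$. By the Hardy--Littlewood maximal inequality, there is $R\in[L,2L]$ such that $e(R)\le C\bar e$ and the average of $e$ over $[R,R+r]$ is at most $C\bar e$ for every $r\le R$. Define $\tilde\gamma=\gamma$ on $(1,R]$ and $\tilde\gamma=\min(\gamma_*,\gamma(R))$ on $(R,\infty)$. Let $\tilde e$ be the function $e$ for $(\tilde\gamma,\lambda)$. It suffices to show that this competitor is local and that $\int_R^\infty\tilde e\le CR\bar e$.

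We first bound $\int_R^\infty(\gamma_*-\tilde\gamma)$. It vanishes unless $\gamma(R)=(1-\delta)\gamma_*(R)$ with $\delta\in(0,1]$. In that case $\gamma_*-\gamma\ge\frac\delta2\gamma_*(R)$ on $[R,R+\delta R]$. Choose $R_1\in[R+\delta R/2,R+\delta R]$ with $e(R_1)\le C\bar e$. By \eqref{eq:legendre},
\[
\partial_s^u\Big(\frac1{\sigma_*}-\frac1\sigma\Big)=\tfrac12(\sigma-\sigma_*)_{uu}+\gamma-\gamma_* .
\]
Integrate this over $[R,R_1]$ against a fixed bump function supported in $|u|<\frac12$. On that set $\rho_*\asymp\sqrt R\asymp1/\sigma_*$, and we have $|1-1/\omega|\le C\sqrt{f_0}$ and $|\omega-1|\le\sqrt{f_0}+f_0$. The Cauchy--Schwarz inequality gives
\[
c\,\delta^2\sqrt R\le\int_R^{R_1}(\gamma_*-\gamma)\,ds\le CR^{1/4}\sqrt{\bar e}.
\]
In particular $\delta$ is small when $L$ is large. So in either case $\tilde\gamma=\gamma_*$ on $[2R,\infty)$, and
\[
\int_R^{2R}(\gamma_*-\tilde\gamma)\,ds\le CR^{1/4}\sqrt{\bar e}.
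\]

Since $(1-\omega^2)_+\le2\sqrt{f_0}$, Lemma~\ref{lem:relax}(c) gives $\tilde e'\le C(\gamma_*-\tilde\gamma)R^{-1/4}\sqrt{\tilde e}$ for $s>R$. Hence $\tilde e\le C\bar e$ on $[R,\infty)$. By Lemma~\ref{lem:relax}(b), the new competitor has $\omega\ge0.9$ for $s\ge CR$, and there $\tilde e'\le-5\tilde e/(4s)$. Therefore $\int_R^\infty\tilde e\le CR\bar e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:upper} and~\ref{lem:dense}, it remains to prove that
\begin{equation}\label{eq:goal}
\liminf_{\eps\to0}\eps^{-3/2}\Delta(\eps)\ge\tfrac43a_*-\cJ(\gamma,\lambda)
\end{equation}
for every local competitor. Fix one, with solution $\Phi$, and take $R$ large.

Let $\eps_n\to0$ and $g(s_n)=\eps_n$. Denote by $\gamma_n,\Phi_n,\rho_n$ the rescalings of the minimizer by $s_n$, and put $b_n=\gamma_n(R)$, which tends to $b=\gamma_*(R)$. In rescaled variables, we test the formula for $\GS(1-\eps_n)$ with $\lambda$ and with the nonincreasing function that equals $\max(\gamma,b_n)$ on $(1,R]$ and $\gamma_n$ afterwards. Let $\psi_n$ be the resulting solution minus $\Phi_n$.

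For $s>R$ we have $\D\psi_n=\frac12\gamma_n(\partial_x\psi_n)^2$, where $\D$ is the operator of $\Phi_n$. Since $\gamma_n\le b_n$ there, the function $\Theta_n=(e^{b_n\psi_n}-1)/b_n$ satisfies $\D\Theta_n\le0$. Also $\psi_n\le\Theta_n$. So the value of $\psi_n$ at the final time and $x=0$ is at most $\E\Theta_n(R,X_R)$. Undoing the rescaling, this contributes at most $s_n^{3/2}\int\rho_n\Theta_n\,dx$ to the functional, with the integral taken at time $R$. Now $\Theta_n(R,\cdot)$ has Gaussian tails and $\rho_n\le Ce^{C|x|}$. Dominated convergence gives
\[
\limsup_n\frac{-\Delta(\eps_n)}{s_n^{3/2}}\le\int\rho_*\Theta\,dx+\frac12\int_1^Rs\gamma\,ds-\lambda-\frac12\int_0^Rs\gamma_*\,ds,
\]
where $\psi=\Phi-\Phi_*$ and $\Theta=(e^{b\psi}-1)/b$, all at time $R$.

Apply \eqref{eq:ito} to the martingale of the blow-up started from $x$ at time $R$, and integrate against $\rho_*(R,x)\,dx$. Using $G_*(s)=s$, and the formula for $B'$ from Lemma~\ref{lem:mono}, we have
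\[
\int\rho_*\Lambda(R,u_*)\,dx=\lambda+\int_1^R\Big(A_*+\frac e2-\frac{s\gamma}2\Big)ds,\qquad\int\rho_*\Lambda_*(R,u_*)\,dx=\int_0^R\Big(A_*-\frac{s\gamma_*}2\Big)ds.
\]
Substituting these, the previous bound becomes
\begin{equation}\label{eq:last}
-\frac43a_*+\frac12\int_1^Re\,ds+\int\rho_*\Big[(\Theta-\psi)+\big(\Phi(R,x)-xu_*-\Lambda(R,u_*)\big)\Big]dx .
\end{equation}

It remains to show that the last integral tends to $0$ as $R\to\infty$. By Lemma~\ref{lem:relax}(b), $|1/\omega-1|\le\delta:=C/R$ at time $R$. Since $x=\int_0^udu/\sigma$, the point $x'$ defined by $u(x')=u_*(x)$ satisfies $|x'-x|\le\delta|x|$. Thus $u(x)$ lies between the two values $u_*(x/(1\pm\delta))$. By \eqref{eq:tails},
\[
|u(x)-u_*(x)|\le C\delta e^{-x^2/4R},\qquad|\psi(x)|\le C\delta\sqrt R\,e^{-x^2/4R},
\]
the second bound following from the first by integrating from infinity. The first term in the bracket of \eqref{eq:last} lies between $0$ and $b\psi^2$. By convexity, the second lies between $0$ and $(x-x')(u(x)-u_*(x))$. Since $\rho_*\le C\sqrt R\,e^{C|x|/\sqrt R}$, the integral is $O(\delta^2R^{3/2})=O(R^{-1/2})$. This proves \eqref{eq:goal}.

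Hence $\eps^{-3/2}\Delta(\eps)\to C_*$ when $\xi''(1)=1$, and the general case follows by scaling $H_N$. The bound $C_*\le\frac43a_*$ is clear from \eqref{eq:Cstar}, and $C_*>0.76$ follows from Theorem~\ref{thm:explicit}.
\end{proof}

\end{document}
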